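\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\barany}{B\'ar\'any}
\newcommand{\blagojevic}{Blagojevi\'c}
\newcommand{\matousek}{Matou\v{s}ek}
\newcommand{\vrecica}{Vre\'cica}
\newcommand{\zivaljevic}{\v{Z}ivaljevi\'c}

\begin{document}

\title{\textsf{The \barany--Larman and Tverberg--\vrecica\ conjectures\\ hold up to an additive constant}}
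\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We show that for every $m$ there is a constant $c=c(m)$ with the following property.
Let $r_0,\dots,r_k$ be arbitrary positive integers and let $C^0,\dots,C^k$ be colored point sets in $\R^{m+k}$, where $C^\ell$ has $(m+1)(r_\ell+c)$ points, at most $r_\ell+c$ of any one color.
Then each $C^\ell$ contains $r_\ell$ disjoint colorful sets such that a single $k$-plane meets the convex hulls of all these sets.
No primality or parity assumption is needed.
Thus the conjectures of \barany--Larman and of Tverberg--\vrecica, and the colorful transversal conjecture of \blagojevic, Matschke and Ziegler, are true up to a number of additional points that depends only on the codimension~$m$.
For the last of these conjectures, additional points are known to be necessary.

The proof uses no group action. It combines a version of Gromov's overlap theorem in which the measures move with the point, a fixed point equation for these measures, and a rounding theorem with bounded loss for fractional matchings of simplices.
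\end{abstract}

\section{Introduction}

Tverberg and \vrecica\ \cite{TV93} proposed in 1993 a statement that has Tverberg's theorem at one end and a ham sandwich theorem at the other.
Throughout, points are labeled and may coincide, and a \emph{transversal} of a family of point sets is an affine plane that meets the convex hull of each of them.

\begin{conjecture}[Tverberg--\vrecica]\label{conjTV}
Suppose that $0\le k\le d$ and that $C^\ell$ consists of $(r_\ell-1)(d-k+1)+1$ points of $\R^d$, for $\ell=0,\dots,k$.
Then there are partitions $C^\ell=F^\ell_1\uplus\dots\uplus F^\ell_{r_\ell}$ such that the family of all $F^\ell_j$ has a $k$-dimensional transversal.
\end{conjecture}

\noindent The literature contains the following cases:
\begin{itemize}\setlength{\itemsep}{0pt}
\item $k=0$ \cite{Tve66}, $k=d-1$ \cite{TV93}, and the trivial case $k=d$;
\item $k=d-2$, if two additional points per set are allowed \cite{TV93};
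\item all $r_\ell$ are powers of one prime $p$, and $p(d-k)$ is even (Karasev \cite{Kar07}, extending \zivaljevic\ \cite{Ziv99} and \vrecica\ \cite{Vre03}).
\end{itemize}
Sadovek and Sober\'on \cite{SS24} proved analogues for complex planes.
For arbitrary $r_\ell$ and $d-k\ge3$, the only general bound we know of comes from rounding each $r_\ell$ up to a power of two, which can nearly double the number of points.

A subset of a colored set is \emph{colorful} if no color occurs in it twice.
Let $t(d,r)$ be the least $t$ such that any $d+1$ color classes of $t$ points in $\R^d$ contain $r$ disjoint colorful sets whose convex hulls share a point.

\begin{conjecture}[\barany--Larman \cite{BL92}]\label{conjBL}
$t(d,r)=r$ for all $d$ and $r$.
\end{conjecture}

\noindent
The cases $d\le2$ and $r=2$ are in \cite{BL92}, and \zivaljevic\ and \vrecica\ \cite{ZV92} proved $t(d,r)=O(r)$.
The conjecture holds if $r+1$ is prime, by \blagojevic, Matschke and Ziegler \cite{BMZ15}, and if $r$ is prime, by Sober\'on \cite{Sob26}.
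For other $r$ one passes to the next prime, which gives $t(d,r)\le r+O(r^{0.525})$ by \cite{BHP01}.
Since prime gaps are unbounded, this approach cannot give a bounded error.

Our starting point is the paper \cite{BMZ11}, which brings the two problems together.

\begin{conjecture}[\blagojevic--Matschke--Ziegler]\label{conjBMZ}
In Conjecture~\ref{conjTV}, let $C^\ell$ be colored with at most $r_\ell-1$ points of each color. Then all the parts $F^\ell_j$ can be chosen colorful.
\end{conjecture}

\noindent
It is proved there when all $r_\ell$ equal one prime $r$, and either $k=0$ or $r(d-k)$ is even.
In general it is false: Sober\'on \cite{Sob26} gave a counterexample with $k=0$, $d=3$ and $r_0=4$.
We show that all arithmetic assumptions can be removed at the price of boundedly many points.

\begin{theorem}[Main Theorem]\label{thmMain}
For every $m\ge0$ there is an integer $c=c(m)$ with the following property.
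Let $0\le k\le d$ with $d-k=m$, and let $r_0,\dots,r_k\ge1$.
For $\ell=0,\dots,k$ let $C^\ell$ be a colored set of at least $(m+1)(r_\ell+c)$ points in $\R^d$, with at most $r_\ell+c$ points of each color.
Then there are pairwise disjoint colorful sets $F^\ell_1,\dots,F^\ell_{r_\ell}\subseteq C^\ell$ such that the family of all $F^\ell_j$ has a $k$-dimensional transversal.
\end{theorem}

\begin{corollary}\label{corMain}
\textnormal{(i)} $t(d,r)\le r+c(d)$ for all $d$ and $r$.

\textnormal{(ii)} Conjectures \ref{conjTV} and \ref{conjBMZ} hold for all $d,k,r_0,\dots,r_k$ if the size of each $C^\ell$ is increased by $(m+1)c(m)+m$, where $m=d-k$.
\end{corollary}

So for fixed codimension, the number of points needed in each of the three problems is determined up to $O(1)$, uniformly in $k$ and in $r_0,\dots,r_k$.
We do not decide Conjectures \ref{conjTV} and \ref{conjBL} in their exact form.
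Our constant is very large, and unlike the proofs in \cite{BMZ11,BMZ15}, ours does not extend to continuous maps.

The arithmetic assumptions in earlier work come from a group that permutes the parts. We never list the parts in a configuration space.
Instead we look for a point $x$ such that the hypergraph of colorful simplices containing $x$ has a nearly perfect matching.
Section~\ref{secTools} provides three tools for this.
Section~\ref{secParam} combines them into a colored Tverberg theorem for vector bundles, which needs only cohomology modulo~$2$.
Section~\ref{secProof} applies it over the Grassmannian and discusses tightness.

\section{The colored Tverberg problem without symmetry}\label{secTools}

Fix $m\ge1$ and a vertex set $V=V_0\uplus\dots\uplus V_m$ with $|V_i|=N\ge 2$.
Let $K=V_0*\dots*V_m$ be the complex of colorful sets and $\cE$ the set of its facets.
A \emph{hypergraph} is a subset $H\subseteq\cE$, and a \emph{matching} is a set of pairwise disjoint edges.
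A \emph{fractional matching} of $H$ is a vector $y\in\R_{\ge0}^{\cE}$ supported on $H$ whose \emph{loads} $\sum_{e\ni v}y_e$ are at most~$1$.
It is \emph{perfect} if all loads are equal to $1$, and then $\sum_e y_e=N$.

We put a probability measure on each color class. Let
\[
\Omega:=\Big\{\mu\in\R_{\ge0}^V:\ \sum_{v\in V_i}\mu_v=1\ \text{ for all } i\Big\},
\qquad \mu_A:=\prod_{v\in A}\mu_v,
\qquad \mu[H]:=\sum_{e\in H}\mu_e .
\]

Suppose that $V$ is placed in $\R^m$, and let $H_x$ consist of the facets whose convex hull contains~$x$.
For fixed $\mu$, the overlap theorem of Gromov \cite{Gro10}, in the colored form of Karasev \cite{Kar12}, gives a point with $\mu[H_x]\ge1/(m+1)!$.
This alone says little about matchings, since many vertices may lie in no edge of $H_x$.
Our plan is to let $\mu$ depend on $x$ and favor the vertices that are hard to cover.
If $H_x$ is dense even for this $\mu$, then it has a well spread perfect fractional matching, and such a fractional matching can be rounded.

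\subsubsection*{Avoiding a sparse hypergraph}

The first lemma is the Gromov--Karasev coning argument \cite{Gro10,Kar12}, carried out for varying measures.

\begin{lemma}\label{lemSelection}
Let $Z$ be a finite simplicial complex of dimension at most $m$.
For each point $z\in Z$ let $\mu^z\in\Omega$ and $H_z\subseteq\cE$ be given.
Assume that $\mu^z$ is continuous in $z$, that $\{z: e\in H_z\}$ is closed for every $e$, and that $\mu^z[H_z]<1/(m+1)!$ for all $z$.
Then there is a continuous map $s:Z\to K$ such that each $s(z)$ lies in a facet $e\notin H_z$.
\end{lemma}

\begin{proof}
For a face $\varphi$ of $K$, possibly empty, put
\[
\deg(\varphi;G,\mu):=\sum_{e\in G,\ e\supseteq\varphi}\mu_{e\setminus\varphi}.
\]
This equals $1$ if the hypergraph $G$ contains all facets through $\varphi$. If $\varphi$ misses $V_j$, then
\begin{equation}\label{eqAverage}
\deg(\varphi;G,\mu)=\sum_{v\in V_j}\mu_v\deg(\varphi\cup v;G,\mu).
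\end{equation}

The function $z\mapsto\mu^z[H_z]$ is upper semicontinuous, so it has a maximum $\alpha$.
Choose $\delta>0$ with $\alpha+(m+1)\delta<1/(m+1)!$.
The sets $\{z: H_z\subseteq H_{z'},\ \mu^z[H_{z'}]<\alpha+\delta\}$, for $z'\in Z$, form an open cover of~$Z$.
Subdivide $Z$ so finely that the closed star of each vertex lies in one of these sets, and that each of the finitely many functions $z\mapsto\deg(\varphi;G,\mu^z)$ varies by at most $\delta$ on every simplex.

For a vertex $a$ of $Z$, let $G_a$ be the union of the $H_z$ over the closed star of $a$. Then $\mu^a[G_a]\le\alpha+\delta$.
For a simplex $\sigma$, let $G_\sigma$ be the intersection of the $G_a$ over its vertices, and let $\mu^\sigma$ be the measure at its barycenter.
Thus $H_z\subseteq G_\sigma\subseteq G_\tau$ for all $z\in\sigma$ and all nonempty faces $\tau$ of $\sigma$.

By induction on $j$ we choose a vertex $v(\sigma)\in V_j$ for every $j$-simplex $\sigma$, such that
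\begin{equation}\label{eqFlags}
D(\sigma):=\sum_{\sigma_0\subset\dots\subset\sigma_j=\sigma}
\deg\big(\{v(\sigma_0),\dots,v(\sigma_j)\};G_\sigma,\mu^\sigma\big)\ \le\ (j+1)!\,\big(\alpha+(j+1)\delta\big).
\end{equation}
Here the sum runs over the $(j+1)!$ complete flags of faces of $\sigma$.
Pick $v(\sigma)\in V_j$ at random according to $\mu^\sigma$, and use \eqref{eqAverage}.
For $j=0$ the expectation of $D(\sigma)$ is $\mu^\sigma[G_\sigma]\le\alpha+\delta$.
For $j\ge1$ it is at most $\sum_\tau(D(\tau)+j!\,\delta)$, summed over the $j+1$ facets $\tau$ of $\sigma$.
By induction this is at most the right-hand side of \eqref{eqFlags}. So a suitable $v(\sigma)$ exists.

The assignment $\sigma\mapsto v(\sigma)$ is a simplicial map $s$ from the barycentric subdivision of $Z$ to $K$.
If $z\in\sigma$, then $s(z)$ lies in one of the faces that occur in \eqref{eqFlags}.
As $D(\sigma)<1$, some facet through this face is not in $G_\sigma$, and hence not in $H_z$.
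\end{proof}

\subsubsection*{Balancing the measures}

Put $\kappa:=(m+1)\,(m+1)!$. We call a fractional matching $y$ \emph{flat} if there is a $\mu\in\Omega$ such that
\begin{equation}\label{eqFlat}
y_e\ \le\ \kappa\,\mu_{e\setminus v}\qquad\text{for all } e\in\cE \text{ and all } v\in e.
\end{equation}
The next lemma produces flat fractional matchings from fixed points, in the spirit of matrix scaling.

\begin{lemma}\label{lemBalance}
There is a continuous map $\Phi:[0,1]^{\cE}\times\Omega\to\Omega$ with the following property.
If $\Phi(h,\mu)=\mu$ and $\sum_e h_e\mu_e\ge1/(m+1)!$, then the hypergraph $\{e:h_e>0\}$ has a flat perfect fractional matching.
\end{lemma}

\begin{proof}
Define
\[
w_e:=h_e\min_{v\in e}\mu_{e\setminus v},\qquad
\lambda_v:=\sum_{e\ni v}w_e,\qquad
\lambda:=\frac1N\sum_{e\in\cE}w_e,\qquad
\Phi(h,\mu)_v:=\mu_v+\frac{\lambda-\lambda_v}{N}.
\]
For $v\in V_i$ fix an index $j\ne i$. Summing $w_e\le\mu_{e\setminus V_j}$ over all $e\ni v$ gives $\lambda_v\le N\mu_v$, so $\Phi(h,\mu)_v\ge0$.
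Moreover $\sum_{v\in V_i}\lambda_v=N\lambda$ for each $i$. Hence $\Phi(h,\mu)\in\Omega$.

At a fixed point all $\lambda_v$ are equal to $\lambda$.
If $u\in e$ attains the minimum in the definition of $w_e$, then $h_e\mu_e=w_e\mu_u$. Therefore
\[
\frac1{(m+1)!}\ \le\ \sum_e h_e\mu_e\ \le\ \sum_e w_e\sum_{v\in e}\mu_v\ =\ \sum_{v\in V}\mu_v\lambda_v\ =\ (m+1)\lambda .
\]
So $\lambda\ge1/\kappa$, and $y:=w/\lambda$ is perfect and satisfies \eqref{eqFlat}.
\end{proof}

\subsubsection*{Rounding with bounded loss}

The third tool is where the geometry of convex hulls enters.

\begin{theorem}[Rounding]\label{thmRounding}
For every $m\ge1$ there is an integer $\beta(m)\ge0$ with the following property.
Let $q_v\in\R^m$ $(v\in V)$ be arbitrary points, let $\eta\ge0$, and let $H$ consist of those $e\in\cE$ for which $\conv\{q_v:v\in e\}$ meets the cube $[-\eta,\eta]^m$.
If $H$ has a flat perfect fractional matching, then it has a matching with at least $N-\beta(m)$ edges.
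\end{theorem}

We use two published results. A hyperplane \emph{crosses} a set if it meets the set without containing it.

\begin{theorem}[\matousek\ \cite{Mat92}]\label{thmPartition}
Let $P$ be a set of $n$ distinct points in $\R^D$, $D\ge2$, and let $s$ be an integer with $2\le s<n$.
Then $P$ can be partitioned into classes $P_j$ with $s\le|P_j|<2s$, each contained in a relatively open simplex $\Delta_j$ of some dimension, such that every hyperplane crosses at most $C_D\,(n/s)^{1-1/D}$ of the $\Delta_j$. The constant $C_D$ depends only on $D$.
\end{theorem}

\begin{theorem}[Aharoni--Haxell \cite{AH00}]\label{thmAH}
Let $H_1,\dots,H_t$ be $n$-uniform hypergraphs, not necessarily distinct.
Suppose that for every nonempty $I\subseteq\{1,\dots,t\}$ the union $\bigcup_{i\in I}H_i$ has a matching with more than $n(|I|-1)$ edges.
Then there are pairwise disjoint edges $e_i\in H_i$, $1\le i\le t$.
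\end{theorem}

Steps (1.)--(3.) below are a regularity argument of the kind known for semi-algebraic hypergraphs \cite{BH12,FGLNP12}.
We need the irregular part to be small at \emph{every} vertex, and not only on average. As in Tidor and Yu \cite{TY24}, we therefore start from partitions that do not depend on the relation.

\begin{proof}[Proof of Theorem \ref{thmRounding}]
Let $y$ be a perfect fractional matching of $H$ that satisfies \eqref{eqFlat}.
\smallskip

\noindent\textbf{(1.)}
A facet $e$ belongs to $H$ if and only if the system
\[
t_v\ge0\ \ (v\in e),\qquad \sum_{v\in e}t_v=1,\qquad \sum_{v\in e}t_vq_v\in[-\eta,\eta]^m
\]
is solvable. With $2m$ slack variables this says that a certain vector lies in the cone spanned by the columns of a matrix.
By Carath\'eodory's theorem and Cramer's rule, the answer depends only on the signs, in $\{-,0,+\}$, of the minors of the augmented matrix.
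Each point $q_v$ occurs in just one column. So each minor is a function on $(\R^m)^{m+1}$ that is affine in each of its $m+1$ arguments.
Let $f=f(m)$ be the number of minors, and put
\[
\varepsilon:=\big(2^m\kappa\,(m+1)^2\,f\,m\,(m+3)^{m-1}\big)^{-1}.
\]
Fix an integer $L=L(m)\ge2$ with $2C_{m+1}L^{-1/(m+1)}\le\varepsilon$.
\smallskip

\noindent\textbf{(2.)}
A \emph{piece} is the set of strictly positive convex combinations of a list of at most $m+2$ points of $\R^m$, its \emph{corners}.
An affine function \emph{cuts} the piece if it is positive at one corner and negative at another.

Fix a color $i$. Replace each $v\in V_i$ by $2L\lceil N\mu_v\rceil$ points of the line $\{q_v\}\times\R$, all of these points being distinct.
This gives $n\le4LN$ points in $\R^{m+1}$. Apply Theorem~\ref{thmPartition} with $s=n/L$ and project the simplices to $\R^m$.
We obtain a family $\cS_i$ of at most $L$ pieces.
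A uniformly random one of the $n$ points determines a vertex $u_i\in V_i$ and, through its class, a piece $S_i\in\cS_i$. This random pair satisfies
\begin{equation}\label{eqPieces}
q_{u_i}\in S_i,\qquad \Pr(u_i=v)\ge\mu_v/2\ \ (v\in V_i),\qquad \Pr(g\text{ cuts }S_i)\le\varepsilon
\end{equation}
for every affine function $g$ on $\R^m$.
The last inequality holds because, if $g$ cuts a piece, then the hyperplane $\{g=0\}\times\R$ crosses the corresponding simplex, and each class has probability less than $2/L$.
We take the pairs $(u_i,S_i)$, $0\le i\le m$, to be independent.

Now fix any $v\in V_i$. Call a tuple $(S_j)_{j\ne i}$ \emph{clean for $v$} if each minor has constant sign on $\{q_v\}\times\prod_{j\ne i}S_j$. We claim that
\begin{equation}\label{eqClean}
\Pr\big((S_j)_{j\ne i}\text{ is not clean for }v\big)\ \le\ f\,m\,(m+3)^{m-1}\varepsilon .
\end{equation}
The \emph{test points} of a piece are its corners and their barycenter.
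Choose a minor and an index $j\ne i$. Substitute $q_v$ for the $i$th argument, and a test point of $S_{j'}$ for each argument $j'\notin\{i,j\}$.
The result is an affine function of the $j$th argument. By independence it cuts $S_j$ with probability at most $\varepsilon$.
There are at most $f\,m\,(m+3)^{m-1}$ such events, so it suffices to show that the tuple is clean if none of them occurs.

Suppose then that a minor is positive at some tuple of corners, and replace these corners by barycenters one at a time.
At each step the relevant affine function is positive at one corner and negative at none, so the value stays positive.
Hence the minor is positive at the tuple of barycenters. The same holds with ``negative'' in place of ``positive''.
So the minor does not take both signs on the tuples of corners.
Each of its values on the product of the pieces is a strictly positive combination of the values at all tuples of corners. Thus its sign is constant, and \eqref{eqClean} follows.
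\smallskip

\noindent\textbf{(3.)}
Call a tuple $(S_j)_{j\ne i}\in\prod_{j\ne i}\cS_j$ \emph{full for} $v\in V_i$ if the convex hull of $q_v$ and any points $p_j\in S_j$ $(j\ne i)$ meets the cube.
Two vertices of $V_i$ are \emph{equivalent} if their points lie in the same members of $\cS_i$ and the same tuples are full for them.
There are at most $2^{L+L^m}$ equivalence classes in each color.
The \emph{type} of $e\in\cE$ is the list of the classes of its vertices, so the number of types is at most
\[
\beta(m):=2^{(m+1)(L+L^m)} .
\]
A type is \emph{complete} if all facets of that type are in $H$. Let $H'$ be the set of edges of $H$ whose type is not complete.

Let $v\in V_i$ and $e=\{v\}\cup\{u_j:j\ne i\}$. Suppose that $e\in H$ and that $(S_j)_{j\ne i}$ is clean for $v$.
By (1.) this tuple is full for $v$. Hence the type of $e$ is complete, by the definition of equivalence.
So $\Pr(e\in H')$ is at most the probability in \eqref{eqClean}. With \eqref{eqFlat} and \eqref{eqPieces} we obtain, for every vertex $v$,
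\begin{equation}\label{eqLowLoad}
\sum_{e\in H',\ e\ni v}y_e\ \le\ \kappa\sum_{e\in H',\ e\ni v}\mu_{e\setminus v}\ \le\ 2^m\kappa\,f\,m\,(m+3)^{m-1}\varepsilon\ =\ \frac1{(m+1)^2}.
\end{equation}

\noindent\textbf{(4.)}
For a type $T$ let $H_T$ be the set of edges of $H$ of that type, and let $y(T)$ be their total weight.
We construct a matching that has exactly $\lfloor y(T)\rfloor$ edges of each type $T$. Since $\sum_Ty(T)=N$, this proves the theorem.

First form a list that contains $\lfloor y(T)\rfloor$ copies of $H_T$ for each type $T$ that is not complete.
The union $U\subseteq H'$ of a nonempty sublist $I$ has weight at least $|I|$.
If a maximal matching of $U$ has $a$ edges, then its $(m+1)a$ vertices meet every edge of $U$.
So \eqref{eqLowLoad} gives $|I|\le(m+1)a/(m+1)^2$, that is, $a\ge(m+1)|I|$.
By Theorem~\ref{thmAH} there is a matching with the required number of edges of all these types.

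For a complete type, any unused vertices from the right classes form an edge.
There are enough of them, since for every class $X$ the sum of $y(T)$ over the types that involve $X$ is equal to $|X|$.
\end{proof}

\section{A parametrized colored Tverberg theorem}\label{secParam}

The following theorem plays the role that the Borsuk--Ulam type theorem and the intersection lemma have in \cite{BMZ11}.
Homology and cohomology are singular, with coefficients in $\Z_2$.

\begin{theorem}\label{thmParam}
Let $B$ be a closed manifold. For $\ell=0,\dots,k$ let
\begin{itemize}\setlength{\itemsep}{0pt}
\item $E^\ell\to B$ be a real vector bundle of rank $m_\ell\ge1$,
\item $V^\ell=V^\ell_0\uplus\dots\uplus V^\ell_{m_\ell}$ be a set whose color classes all have size $N_\ell\ge2$,
\item $p_v$ $(v\in V^\ell)$ be continuous sections of $E^\ell$.
\end{itemize}
Suppose that
\begin{itemize}\setlength{\itemsep}{0pt}
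\item $\zeta\to B$ is a real vector bundle whose top Stiefel--Whitney class $w$ is not zero $(w=1$ for rank $0)$, and
\item $\Psi:E^0\oplus\dots\oplus E^k\to\zeta$ is a continuous map over $B$.
\end{itemize}
Then there are $b\in B$ and points $x^\ell\in E^\ell_b$ such that $\Psi(x^0,\dots,x^k)=0$ and, for each $\ell$,
\[
x^\ell\in\conv\{p_v(b):v\in e\}
\]
for at least $N_\ell-\beta(m_\ell)$ pairwise disjoint colorful sets $e\subseteq V^\ell$.
\end{theorem}

For $B$ a point, $k=0$ and $\zeta=0$ this already gives $t(d,r)\le r+\beta(d)$.

\begin{proof}
We use the notation of Section~\ref{secTools} with an upper index $\ell$.
Give the bundles Euclidean metrics, and choose $R>0$ with $|p_v(b)|\le R$ for all $v$ and $b$.
Fix $\eta>0$. For $x\in E^\ell_b$ and $e\in\cE^\ell$ put
\[
h^\ell_e(x):=\max\Big\{0,\ 1-\tfrac1\eta\dist\big(x,\conv\{p_v(b):v\in e\}\big)\Big\},
\qquad H^\ell_x:=\{e:h^\ell_e(x)=1\}.
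\]
The functions $h_e^\ell$ are continuous on $E^\ell$, and $H^\ell_x$ is the hypergraph of facets whose convex hull contains~$x$.
\smallskip

\noindent\textbf{(1.)}
Let $A^\ell$ be the affine hull of $\Omega^\ell$, regarded as a vector space with origin at the barycenter of $\Omega^\ell$.
Let $Y$ be the total space of the vector bundle $\bigoplus_\ell(E^\ell\oplus A^\ell)$ over $B$.
A point of $Y$ has coordinates $b$, $x^\ell\in E^\ell_b$ and $\nu^\ell\in A^\ell$. We write $\mu^\ell$ for the point of $\Omega^\ell$ nearest to $\nu^\ell$.
Consider the open subsets
\[
P_\ell:=\{|x^\ell|>R\},\qquad Q_\ell:=\{\nu^\ell\notin\Omega^\ell\},\qquad Y_\infty:=\bigcup_\ell(P_\ell\cup Q_\ell)
\]
of $Y$. Pulling back the Thom classes of $E^\ell$ and $A^\ell$ along $x^\ell$ and $\nu^\ell$ gives classes
\[
\theta_\ell\in H^{m_\ell}(Y,P_\ell),\qquad \xi_\ell\in H^{\dim A^\ell}(Y,Q_\ell).
\]
The complement of $Y_\infty$ is a bundle of compact convex neighborhoods of the origin. So $\prod_\ell\theta_\ell\xi_\ell$ is the Thom class of $Y\to B$, and by the Thom isomorphism
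\begin{equation}\label{eqProduct}
w\cdot\prod_\ell\theta_\ell\,\xi_\ell\ \ne\ 0\qquad\text{in } H^*(Y,Y_\infty).
\end{equation}

\noindent\textbf{(2.)}
We show that each factor vanishes on one of the open sets
\[
O:=\{\Psi\ne0\},\qquad
Q'_\ell:=\big\{\nu^\ell\ne\Phi^\ell(h^\ell(x^\ell),\mu^\ell)\big\},\qquad
P'_\ell:=\Big\{\mu^\ell[H^\ell_{x^\ell}]<\tfrac1{(m_\ell+1)!}\Big\}.
\]
The last set is open by upper semicontinuity. Note that $Q_\ell\subseteq Q'_\ell$, because $\Phi^\ell$ takes values in $\Omega^\ell$, and that $P_\ell\subseteq P'_\ell$, because $H^\ell_x$ is empty for $|x|>R$.

Over $O$ the pullback of $\zeta$ has a nowhere zero section. So $w$ vanishes on $O$.

For $0\le t\le1$ the vector $\nu^\ell-t\,\Phi^\ell(h^\ell(x^\ell),\mu^\ell)$ is nonzero on $Q_\ell$, since $t\Omega^\ell\subseteq\Omega^\ell$.
For $t=1$ it is nonzero on all of $Q'_\ell$. So $\xi_\ell$ vanishes in $H^*(Q'_\ell,Q_\ell)$.

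To see that $\theta_\ell$ vanishes in $H^{m_\ell}(P'_\ell,P_\ell)$, it suffices to evaluate it on homology classes, as the coefficients form a field.
Each class in $H_{m_\ell}(P'_\ell,P_\ell)$ is carried by a map $(Z,Z_0)\to(P'_\ell,P_\ell)$ from a finite simplicial pair of dimension at most $m_\ell$.
Write $b(z)$, $x(z)$ and $\mu^z$ for the values of $b$, $x^\ell$ and $\mu^\ell$ at the image of $z\in Z$.
Lemma~\ref{lemSelection} applies to $\mu^z$ and $H_z:=H^\ell_{x(z)}$, and gives a map $s:Z\to K^\ell$.
Let $g(z)\in E^\ell_{b(z)}$ be the image of $s(z)$ under the simplexwise affine map with $v\mapsto p_v(b(z))$.
Then $g$ is continuous and $|g(z)|\le R$. Moreover $g(z)\ne x(z)$, since $g(z)$ lies in the convex hull of a facet outside $H_z$.
Thus $x(z)-t\,g(z)$ is nonzero on $Z_0$ for all $t\in[0,1]$, and nonzero on all of $Z$ for $t=1$.
Hence $\theta_\ell$ pulls back to zero in $H^{m_\ell}(Z,Z_0)$, as required.
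\smallskip

\noindent\textbf{(3.)}
By (2.) and the exact sequences of pairs and triples, the classes $w$, $\xi_\ell$ and $\theta_\ell$ lift to $H^*(Y,O)$, $H^*(Y,Q'_\ell)$ and $H^*(Y,P'_\ell)$.
So the product \eqref{eqProduct} comes from the cohomology of $Y$ relative to the union of all these open sets.
As the product is not zero, some point of $Y$ lies in none of them.
At this point $\Psi=0$, and for every $\ell$
\[
|x^\ell|\le R,\qquad \nu^\ell=\mu^\ell=\Phi^\ell(h^\ell(x^\ell),\mu^\ell),\qquad
\sum_e h^\ell_e(x^\ell)\,\mu^\ell_e\ \ge\ \mu^\ell[H^\ell_{x^\ell}]\ \ge\ \frac1{(m_\ell+1)!}.
\]
By Lemma~\ref{lemBalance}, the facets whose convex hull has distance less than $\eta$ from $x^\ell$ support a flat perfect fractional matching.
Identify $E^\ell_b$ isometrically with $\R^{m_\ell}$, and apply Theorem~\ref{thmRounding} to the points $q_v=p_v(b)-x^\ell$.
This gives a matching $M^\ell$ of at least $N_\ell-\beta(m_\ell)$ facets, whose convex hulls have distance at most $\eta\sqrt{m_\ell}$ from $x^\ell$.

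Finally let $\eta\to0$. Along a subsequence the matchings $M^\ell$ are constant and, by compactness, the points $(b,x^0,\dots,x^k)$ converge.
The limit has the required properties.
\end{proof}

\section{Proof of the Main Theorem}\label{secProof}

As in \cite{Ziv99,Vre03,Kar07,BMZ11}, we project to all $(d-k)$-dimensional subspaces at once.
To pass from arbitrary colorings to color classes of equal size, we add points in new coordinate directions. This is the reduction idea of \cite{BMZ15}, applied here in each fiber.

\begin{proof}[Proof of Theorem \ref{thmMain}]
For $m=0$ take $c=0$, singletons as the sets $F_j^\ell$, and $\R^d$ as the transversal. Let $m\ge1$ and put
\[
\beta:=\max\{\beta(m),\beta(2m+3)\},\qquad s:=m+3,\qquad g:=s(\beta+1),\qquad c:=\beta+2g.
\]
Let $B$ be the Grassmannian of $m$-dimensional linear subspaces of $\R^d$, and let $\gamma\to B$ be the tautological bundle.
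A point $v\in\R^d$ defines the section $b\mapsto\pi_b(v)$ of $\gamma$, where $\pi_b$ is the orthogonal projection onto $b$.
The top Stiefel--Whitney class $w_m(\gamma)^k$ of $\zeta:=\gamma^{\oplus k}$ is not zero.
Indeed, $\zeta$ has rank $mk=\dim B$, and the section given by $k$ linearly independent vectors has a single zero, their orthogonal complement, which is transversal.

For each $\ell$ we now define the data $E^\ell$, $V^\ell$ and $p_v$ of Theorem~\ref{thmParam}.
Put $N=N_\ell:=r_\ell+g+\beta$.
By assumption, $C^\ell$ has at least $(m+1)(N+g)$ points, and at most $N+g$ of each color.
\smallskip

\noindent\emph{Case 1: At least $m+1$ colors have $N$ or more points.}
Let $V^\ell$ consist of $N$ points from each of $m+1$ such colors. Put $E^\ell:=\gamma$ and $p_v(b):=\pi_b(v)$.
\smallskip

\noindent\emph{Case 2: At most $m$ colors have $N$ or more points.}
Shrinking these classes to size $N$ removes at most $mg$ points.
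So we can keep exactly $(m+1)N+g$ points, with at most $N$ of each color. This is at most $(m+2)N$ points.
As long as two color classes together have at most $N$ points, merge them. A set that is colorful afterwards was colorful before.
In the end all classes but at most one have more than $N/2$ points, so there are at most $2m+4=m+s+1$ classes.
Add empty classes to make their number exactly $m+s+1$, and fill every class up to size $N$ with new vertices. The number of new vertices is
\[
(m+s+1)N-(m+1)N-g\ =\ s\,(N-\beta-1).
\]
Let $V^\ell$ be the resulting colored set and $E^\ell:=\gamma\oplus\R^s$, which has rank $m+s=2m+3$.
For an original point $v$ put $p_v(b):=(\pi_b(v),0)$.
Divide the new vertices arbitrarily into $s$ groups of size $N-\beta-1$, and give those in the $j$th group the constant section $(0,\mathbf e_j)$, where $\mathbf e_1,\dots,\mathbf e_s$ is the standard basis of $\R^s$.
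\smallskip

Write $\bar x^\ell$ for the $\gamma$-component of $x^\ell\in E^\ell$, and apply Theorem~\ref{thmParam} with
\[
\Psi(x^0,\dots,x^k):=(\bar x^1-\bar x^0,\dots,\bar x^k-\bar x^0).
\]
We obtain a subspace $b\in B$ and points $x^\ell$ with a common $\gamma$-component $\bar x\in b$, such that $x^\ell$ lies in the convex hulls of $N_\ell-\beta\ge r_\ell$ disjoint colorful subsets of $V^\ell$.

In Case 2, for each $j$ one of these $N_\ell-\beta$ subsets misses the $j$th group of new vertices. So the $\R^s$-component of $x^\ell$ is zero.
All sections have nonnegative $\R^s$-coordinates, hence the new vertices have coefficient zero in every convex combination that represents $x^\ell$, and we may delete them.

In both cases we have found disjoint colorful sets $F^\ell_1,\dots,F^\ell_{r_\ell}\subseteq C^\ell$ with $\bar x\in\pi_b(\conv F^\ell_j)$ for all $j$.
The $k$-plane $\bar x+b^\perp$ is the required transversal.
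\end{proof}

\begin{proof}[Proof of Corollary \ref{corMain}]
Part (i) is the case $k=0$ with $d+1$ color classes of size $r+c(d)$.
For (ii), note that
\[
(r_\ell-1)(m+1)+1+(m+1)c+m\ =\ (m+1)(r_\ell+c).
\]
So the Main Theorem applies, where for Conjecture~\ref{conjTV} each point gets its own color.
No color occurs more than $r_\ell$ times in $C^\ell$. Therefore the unused points can be added one at a time, each to a part that does not yet contain its color.
\end{proof}

\subsubsection*{Tightness of the Main Theorem \ref{thmMain}}

The following standard example (compare \cite{BMZ11}) shows that only the additive constant can be improved, even without colors.

\begin{observation}
Let $m=d-k\ge1$ and $r_0\ge2$. There are sets $C^0,\dots,C^k$ in $\R^d$ with $|C^0|=(r_0-1)(m+1)$, the others being arbitrarily large, such that no partitions into $r_0,\dots,r_k$ parts have a $k$-dimensional transversal.
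\end{observation}

\begin{proof}
Write $\R^d=\R^k\times\R^m$. For $\ell\ge1$ place all points of $C^\ell$ at $(\mathbf e_\ell,0)$.
Let $C^0$ have $r_0-1$ points at each vertex of an $m$-simplex in $\{0\}\times\R^m$.
A transversal projects onto $\R^k$, and so it meets $\{0\}\times\R^m$ in a single point.
This point lies in the convex hulls of all $r_0$ parts of $C^0$.
But each vertex of the simplex is missed by some part. So all barycentric coordinates of the point vanish, which is impossible.
\end{proof}

\begin{remark}
Let $e(m)$ be the least number of additional points per set that makes Conjecture~\ref{conjBMZ} true in codimension $m$, for all $k$ and all $r_0,\dots,r_k$.
Corollary~\ref{corMain} says that $e(m)$ is finite, and Sober\'on's example \cite{Sob26} gives $e(3)\ge1$.
For $m+1$ color classes of equal size, our argument loses nothing before step (4.) of the proof of Theorem~\ref{thmRounding}.
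We do not know the order of growth of $e(m)$.
\end{remark}

\end{document}
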